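\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rank}

\title{Viehweg hyperbolicity for families of curves and abelian varieties\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
We prove Viehweg's hyperbolicity conjecture for families of curves in characteristic $p$: the base of a smooth family of curves of genus $g\ge2$ with maximal variation is of log general type if $p>2g+1$. The bound on $p$ is sharp, and it can be dropped for families with semistable reduction. The base has arbitrary dimension and the moduli map may be inseparable. The same holds for principally polarized abelian varieties of dimension $g$ and generic $p$-rank at least $g-1$. As a consequence, the exceptional locus of the Siegel modular variety is exactly the locus of $p$-rank at most $g-2$, for every $p$. The proof combines a formula for the log canonical class along an inseparable map with an infinite descent on Dieudonn\'e crystals.

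\tableofcontents

\section{Introduction}

\subsection{Overview}

A complex curve that carries a non-isotrivial smooth family of curves of genus at least two is hyperbolic. Viehweg conjectured an extension to all dimensions: the base $U$ of a smooth family of canonically polarized varieties is of log general type as soon as the family has \emph{maximal variation}, that is, the moduli map is generically finite onto its image. Over $\mathbb C$ this is now a theorem. Its proof rests on Hodge theory and on the generic semipositivity of cotangent bundles, and neither is available in characteristic $p$. In fact the statement itself needs some care there.

\medskip\noindent\textbf{Example:} Let $p=2g+1\ge5$. The curves $y^2=x^p+x^2+t$ form a non-isotrivial smooth family of genus $g$ over $\mathbb G_m$. For abelian varieties even a complete base can fail to be hyperbolic, since Moret-Bailly \cite{MB} constructed non-isotrivial families of principally polarized abelian surfaces over $\mathbb P^1$.

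\medskip
There is a further difficulty in dimension at least two. The moduli map can be inseparable without factoring through the Frobenius morphism of $U$, so one cannot reduce to an injective Kodaira--Spencer map by Frobenius descent. Moreover, the Kodaira dimension can drop under an inseparable cover.

\medskip\noindent\textbf{Question:} For which families of curves or abelian varieties in characteristic $p$ is the base of log general type?

\medskip
The following is known.
\begin{enumerate}
\item Szpiro \cite{Szpiro} proved hyperbolicity in characteristic $p$ for semistable families of curves over a base of dimension one. If the base has genus $b$, there are $s$ singular fibers, and the moduli map has inseparable degree $p^e$, he showed that $\omega^2\le 4g(g-1)p^e(2b-2+s)$.
\item In characteristic zero, Viehweg's conjecture was proved by Campana and P\u aun \cite{CP}, after work of Viehweg--Zuo \cite{VZ} and Kebekus--Kov\'acs \cite{KK}. It was extended by Popa and Schnell \cite{PS}. The case of abelian varieties follows from \cite{Zuo}.
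\item Koll\'ar \cite{Kollar} proved in every characteristic that the log cotangent bundle of the moduli stack of stable curves is nef. Positivity of this kind passes to the log canonical class of $U$ when the moduli map is separable.
\item Alexandre \cite{Alexandre} proved that for $p\ge g^2+3g+1$, subvarieties of codimension at most $g-1$ of a compactified Siegel modular variety are of log general type, under smoothness and normal crossing assumptions.
\end{enumerate}
We know of no earlier result for curves over a base of arbitrary dimension that allows inseparable moduli maps, or for arbitrary generically ordinary subvarieties of the Siegel modular variety. This paper treats both.

\subsection{Statement of the main results}

Let $k$ be an algebraically closed field of characteristic $p$. Let $U$ be a normal quasi-projective variety over $k$ of dimension $d\ge1$, let $X$ be any normal projective compactification, and let $D$ be the sum of the prime divisors contained in $X\setminus U$. Thus resolution of singularities is not assumed. When $X$ is smooth and $X\setminus U$ is a normal crossing divisor, the bigness of $K_X+D$ is the usual condition that $U$ be of log general type.

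We call an abelian scheme $A/U$ \emph{tame} if, for some odd prime $\ell\ne p$, the extension $k(U)(A[\ell])/k(U)$ is tamely ramified along $D$. A family of curves is tame if its Jacobian is. \emph{Every family of dimension or genus $g$ is tame if $p>2g+1$, and a family with semistable reduction at the generic points of $D$ is tame for every $p$} (Lemma \ref{lem:tame}).

Let $U'\to U$ be the \'etale cover given by this extension. It maps to the fine moduli scheme with level $\ell$ structure. Let $Z$ be the closure of the image. For a family of maximal variation, the \emph{exponent} is the least $e\ge0$ such that every element of $k(U')^{p^e}$ is separable over $k(Z)$. For a family $f$ of curves, $\kappa_f\in\Cl(X)_\Q$ denotes the pullback of the class $\kappa=12\lambda-\delta$ on $\overline M_g$.

\begin{thm}\label{thm:curves}
Let $f:\mathcal C\to U$ be a tame smooth family of projective curves of genus $g\ge2$, with maximal variation and exponent $e$. Then $K_X+D$ is big. More precisely, $\kappa_f$ is big and the class
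\begin{equation}\label{eq:szpiro}
K_X+D-\frac{d}{4g(g-1)p^e}\,\kappa_f
\end{equation}
is pseudoeffective.
\end{thm}

For $d=1$ this is Szpiro's inequality, with the same constant.

\begin{thm}\label{thm:abelian}
Let $A\to U$ be a tame principally polarized abelian scheme of relative dimension $g$ with maximal variation. If the generic fiber has $p$-rank at least $g-1$, then $K_X+D$ is big.
\end{thm}

In Section \ref{sec:sharp} we check that the bound $p>2g+1$ for curves and the bound on the $p$-rank are both sharp. We make no claim about families whose variation is not maximal.

\subsection{Applications}

Say that a quasi-projective variety $Z$ is of \emph{log general type} if $K_X+D$ is big for every normal variety $U$ that is projective and birational over $Z$, and every compactification $(X,D)$ of $U$ as above. The \emph{exceptional locus} of a variety, in the sense of Lang, is the Zariski closure of the union of its closed subvarieties of positive dimension that are not of log general type. Over $\mathbb C$ it is empty for the moduli spaces below.

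\begin{coro}\label{cor:exc}
Let $p$ be any prime and let $N\ge3$ be prime to $p$.
\begin{enumerate}
\item For $g\ge2$, the exceptional locus of the moduli scheme $M_{g}[N]$ of smooth curves with level $N$ structure over $k$ is empty.
\item The exceptional locus of the Siegel modular variety $A_g[N]$ over $k$ is the locus of $p$-rank at most $g-2$.
\end{enumerate}
\end{coro}

In particular, for $g\ge2$ the exceptional locus of $A_g[N]$ has codimension two, whatever $g$ and $p$ are.

\subsection{Ingredients of the proof}

\subsubsection{The log canonical class as a convex combination}

We factor the inseparable part of the moduli map as $X=X_0\to X_1\to\cdots\to X_e$, dividing at each stage by the kernel of the Kodaira--Spencer map. Such factorizations are a standard tool, see \cite{Ekedahl,HPZ,PW}. Let $N_i\subseteq\Omega_{X_i}(\log D_i)$ be the saturated subsheaf spanned by differentials from the moduli space. We show that $K_X+D$ is a convex combination of the classes $c_1(N_i)$. So we only need positivity for quotients of the log cotangent bundle of the moduli space, and no semipositivity of $\Omega_X(\log D)$ is required.

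For curves, this positivity comes from Szpiro's use of the Hodge index theorem and from the trace of Frobenius, applied as in Patakfalvi's proof of semipositivity \cite{Patakfalvi}.

\subsubsection{Modifications of crystals and Hasse invariants}

For abelian varieties the same method shows only that a multiple of $K_X+D$ is effective. If this class is not big, there is a degree function on which it vanishes. The positive part of the Hodge bundle is then horizontal, and modifying the Dieudonn\'e crystal along it divides the degree of the Hodge bundle by $p$. This can be repeated indefinitely. On the other hand, a Hasse invariant bounds all these degrees from below.

Passing to an $F,V$-stable sublattice in order to compare Hodge bundles is a technique of Helm \cite{Helm}, applied to positivity questions by Yang \cite{Yang}. Over curves, R\"ossler \cite{Rossler} and Yuan \cite{Yuan} studied Hodge bundles through the isogenies attached to their Harder--Narasimhan filtrations, and the semipositivity of the Hodge bundle in the ordinary case appears in \cite{Rossler}.

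\subsubsection{Structure of the paper}

Section \ref{sec:moduli} fixes notation and states the facts we use about the moduli spaces. Section \ref{sec:calculus} proves the formula for $K_X+D$. Section \ref{sec:sharp} discusses the necessity of the hypotheses. Section \ref{sec:slopes} develops slopes with respect to an arbitrary degree function. The theorems are proved in Section \ref{sec:proof}.

\section{Moduli spaces of curves and abelian varieties}\label{sec:moduli}

\subsection{Notations}

A \emph{pair} $(X,D)$ is a normal projective variety with a reduced Weil divisor. An open subset is \emph{big} if its complement has codimension at least two. By a \emph{bundle on $X$} we mean a vector bundle on some big open subset, which we shrink freely. So we may assume that $X$ and $D$ are smooth and that saturated subsheaves are subbundles. A bundle $E$ has a class $c_1(E)\in\Cl(X)_\Q$, and $E^{(p)}$ is its pullback under the absolute Frobenius. A \emph{finite cover} of $X$ is its normalization in a finite extension of $k(X)$, separable or not.

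For $a,b\in\Cl(X)_\Q$ we write $a\ge b$ if $a-b$ is the class of an effective $\Q$-divisor. Fix an ample class $h$. A class $a$ is \emph{big} if $a\ge th$ for some rational $t>0$, and \emph{pseudoeffective} if $a+th\ge0$ for all rational $t>0$. Both properties are preserved by pullback to finite covers and by pushforward along alterations. The sum of a big class and a pseudoeffective class is big.

\subsection{Compactifications}\label{ssec:compact}

Fix an odd prime $\ell\ne p$. We consider two triples $(M,\overline M,\cE)$, in which $M$ is a smooth fine moduli scheme, $\overline M$ is a projective compactification, and $\cE$ is a vector bundle on $\overline M$ extending $\Omega_M$.

\begin{itemize}
\item \emph{Curves.} Here $M=M_g[\ell]$ and $\overline M$ is the normalization of $\overline M_g$ in $M$. It carries a stable curve $\pi$ extending the universal curve \cite[2.24]{deJong}. We put $\cE=\pi_*\omega_\pi^{\otimes2}$. This is the pullback of the log cotangent bundle of the stack of stable curves \cite[\S2]{HM}. The class $\kappa=\pi_*(c_1(\omega_\pi)^2)$ is ample \cite{Mumford,Cornalba}.
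\item \emph{Abelian varieties.} Here $M=A_g[\ell]$ and $\overline M$ is a smooth projective toroidal compactification with normal crossing boundary $\partial$. With $\omega$ the Hodge bundle, we put $\cE=\Omega_{\overline M}(\log\partial)\simeq\operatorname{Sym}^2\omega$. The class $\lambda=c_1(\omega)$ is the pullback of an ample class on the minimal compactification \cite[Chapters IV, V]{FC}.
\end{itemize}

Logarithmic forms pull back to logarithmic forms, so both triples have the following property.
\begin{quote}
(L) If $Y$ is smooth, $B\subseteq Y$ is a smooth divisor, and $\varphi:Y\to\overline M$ maps $Y\setminus B$ into $M$, then the differential of $\varphi$ extends to $\varphi^*\cE\to\Omega_Y(\log B)$.
\end{quote}

\subsection{Review of logarithmic Dieudonn\'e crystals}\label{ssec:crystal}

Let $Y$ be smooth and let $B$ be a normal crossing divisor. Locally, choose a formal lift of $(Y,B)$ over $W(k)$ and a logarithmic lift $\sigma$ of Frobenius. A \emph{Dieudonn\'e crystal} on $(Y,B)$ is given on such a lift by a finite locally free module $\cM$ with an integrable, topologically quasi-nilpotent logarithmic connection, and horizontal maps
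\[
F:\sigma^*\cM\to\cM,\qquad V:\cM\to\sigma^*\cM,\qquad FV=p,\quad VF=p .
\]
Different choices are compared by the Taylor series of the connection. The reduction $H=\cM/p\cM$ is a vector bundle on $Y$ with a logarithmic connection. On it, $\im V=\Ker F\subseteq H^{(p)}$ and $\Ker V=\im F\subseteq H$ are subbundles, and $F$ induces
\begin{equation}\label{eq:zip}
H^{(p)}/\im V\simeq\Ker V .
\end{equation}
The \emph{stable rank} at a point of $Y$ is the rank at that point of $V^n:H\to H^{(p^n)}$, for any $n\ge\rk H$.

We use the following known fact (\cite[Chapter VI]{FC}, \cite[\S1.3]{MP}). The Dieudonn\'e crystal of the universal abelian scheme over $A_g[\ell]$ extends to a Dieudonn\'e crystal of rank $2g$ on $(\overline M,\partial)$. Its reduction $H$ has a perfect alternating pairing, for which $\omega\subseteq H$ and $\Ker V$ are Lagrangian, and $\im V=\omega^{(p)}$. In particular the stable rank can be computed on $\omega$. At a point of $A_g[\ell]$ it equals the $p$-rank.

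\section{Calculus on inseparable covers}\label{sec:calculus}

\subsection{Covers of height one}

Let $(X,D)$ be a pair with function field $L$, and let $L^p\subseteq L'\subseteq L$ be an intermediate field. The sheaf $\cO_X\cap L'$ defines a normal projective variety $X'$ and a finite homeomorphism $\pi:X\to X'$. Let $D'$ be the reduced image of $D$. Let $N\subseteq\Omega_X(\log D)$ be the subbundle whose generic fiber is spanned by $dL'$.

\begin{lem}\label{lem:heightone}
We have $p(K_X+D)=\pi^*(K_{X'}+D')+(p-1)c_1(N)$.
\end{lem}
\begin{proof}
Let $\cF\subseteq T_X$ be the subbundle of derivations that kill $L'$, so that $X'=X/\cF$. The canonical bundle formula for the quotient by a foliation \cite{Ekedahl,PW} reads
\[
\pi^*K_{X'}=K_X-(p-1)c_1(\cF).
\]
Put $\cF^{\log}=\cF\cap T_X(-\log D)$. Let $P$ be a component of $D$, with image $P'$. Then $\pi^*P'$ is $P$ or $pP$. An ideal descends to $X'$ exactly when it is stable under $\cF$. So $\pi^*P'=P$ if $\cF$ is tangent to $P$, and in this case $\cF^{\log}=\cF$ at the generic point of $P$. Otherwise $\pi^*P'=pP$, and $\cF/\cF^{\log}$ has length one there.

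Let $D^{\rm tr}$ be the sum of the components of the second kind. We obtain
\[
\pi^*(K_{X'}+D')=K_X+D-(p-1)\big(c_1(\cF)-D^{\rm tr}\big)=K_X+D-(p-1)c_1(\cF^{\log}).
\]
Finally $\cF^{\log}$ is the annihilator of $N$, so $c_1(\cF^{\log})=c_1(N)-(K_X+D)$.
\end{proof}

\subsection{The tower attached to a moduli map}\label{ssec:tower}

Let $(M,\overline M,\cE)$ be one of the triples above, and let $U\subseteq X$ and $D$ be as in the introduction. Let $\varphi:U\to M$ be generically finite onto its image, whose closure we call $Z$. Let $e$ be the exponent. Put $L=k(X)$ and
\[
L_i=k(Z)\cdot L^{p^i}\subseteq L,\qquad 0\le i\le e .
\]
Then $L_0=L$ and $L_{i+1}=k(Z)\cdot L_i^p$, and $L_e$ is separable over $k(Z)$. We obtain pairs $(X_i,D_i)$ with function fields $L_i$, and finite homeomorphisms $\rho_i:X\to X_i$.

The inclusion $k(Z)\subseteq L_i$ gives a morphism $\varphi_i$ from a big open subset of $X_i$ to $\overline M$. After shrinking, it maps the complement of $D_i$ into $M$. By (L) we have a map
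\[
\varphi_i^*\cE\longrightarrow\Omega_{X_i}(\log D_i).
\]
Let $N_i$ be the saturation of its image. By separability, $N_e=\Omega_{X_e}(\log D_e)$.

\begin{prop}\label{prop:convex}
In $\Cl(X)_\Q$ we have
\[
K_X+D=\sum_{i=0}^{e-1}\frac{p-1}{p^{i+1}}\,\rho_i^*c_1(N_i)+\frac1{p^e}\,\rho_e^*c_1(N_e).
\]
\end{prop}
\begin{proof}
The generic fiber of $N_i$ is spanned by $dk(Z)$, or equivalently by $dL_{i+1}$. Lemma \ref{lem:heightone} therefore gives
\[
\rho_i^*(K_{X_i}+D_i)=\frac{p-1}p\,\rho_i^*c_1(N_i)+\frac1p\,\rho_{i+1}^*(K_{X_{i+1}}+D_{i+1})
\]
for $0\le i<e$. Substitute these equalities into each other.
\end{proof}

\section{Necessity of the hypotheses}\label{sec:sharp}

The two constructions in this section are classical.

\begin{lem}
If $p=2g+1\ge5$, then Theorem \ref{thm:curves} fails without tameness.
\end{lem}
\begin{proof}
The polynomial $x^p+x^2+t$ has derivative $2x$, so it is separable for $t\ne0$. Thus $y^2=x^p+x^2+t$ defines a smooth family of genus $g$ over $\mathbb G_m$. The fiber at $t=0$ is an irreducible curve with one node, so the moduli map is not constant. But $K_{\mathbb P^1}+[0]+[\infty]=0$.
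\end{proof}

\begin{lem}\label{lem:MB}
Let $g\ge2$. Complete rational curves are Zariski dense in the locus of $p$-rank at most $g-2$ in $A_g[N]$.
\end{lem}
\begin{proof}
The locus of $p$-rank at most $r$ has pure codimension $g-r$ \cite{NO}. So it suffices to find a complete rational curve of $p$-rank $g-2$ through each point $A$ of $p$-rank exactly $g-2$.

The group $A[p^\infty]$ is the orthogonal sum of an ordinary group and a principally quasi-polarized supersingular group $G$ of height $4$. By \cite{KO,LO}, $G$ is the quotient of a superspecial group $G_0$ by a subgroup $\alpha_p$, in such a way that the induced quasi-polarization of $G_0$ has kernel $\alpha_p^2$. Let $A_0\to A$ be the corresponding isogeny. The subgroups $\alpha_p\subseteq\alpha_p^2$ are parametrized by $\mathbb P^1$. As in \cite{MB,LO}, the quotients $A_0/\alpha_p$ form a principally polarized family with level $N$ structure. It passes through $A$, and its Hodge bundle has degree $p-1$, so it is not constant.
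\end{proof}

\section{Slopes}\label{sec:slopes}

Throughout this section $(X,D)$ is a pair.

\subsection{Effectively filtered bundles}

\begin{definition}
A bundle on $X$ is \emph{effectively filtered} if its pullback to some finite cover has a filtration by subbundles whose graded pieces are line bundles with $c_1\ge0$.
\end{definition}

\begin{lem}\label{lem:filtered}
\begin{enumerate}
\item Tensor products and extensions of effectively filtered bundles are effectively filtered. If $E^{(p)}$ is effectively filtered, so is $E$.
\item If $E$ is effectively filtered and $E\to E'$ is generically surjective, then $E'$ is effectively filtered and $c_1(E')\ge0$.
\item If there is a generically bijective map $v:E\to E^{(p)}$, then $E$ is effectively filtered.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is clear. For (2), filter the pullback of $E'$ by the saturations of the images. Each nonzero graded piece is a line bundle that receives a nonzero map from one with $c_1\ge0$. Adding the classes and pushing forward gives $c_1(E')\ge0$.

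For (3), Lang's theorem shows that the solutions of $v(x)=x^{(p)}$ span the generic fiber of $E$ over a finite separable extension. Consider a prime divisor of the corresponding cover. In a local basis the equation reads $x_i^p=\sum_jv_{ij}x_j$ with regular $v_{ij}$. If $m$ is the least valuation of a coordinate of $x\neq0$, then $pm\ge m$, so $m\ge0$. Hence the solutions are regular sections, and (2) applies to the resulting map from a trivial bundle.
\end{proof}

\subsection{Degree functions}

\begin{definition}
A \emph{degree function} on $X$ is a $\Q$-linear map $\gamma:\Cl(X)_\Q\to\mathbb R$ such that $\gamma(h)=1$ and $\gamma(a)\ge0$ whenever $a\ge0$.
\end{definition}

A degree function is positive on big classes. The converse also holds.

\begin{lem}\label{lem:HB}
If $a$ is not big, there is a degree function with $\gamma(a)\le0$.
\end{lem}
\begin{proof}
Put $n(b)=\inf\{t\in\Q: th\ge b\}$. The set is nonempty since $h$ is ample, and it is bounded below by $(b\cdot h^{d-1})/h^d$. The function $n$ is sublinear, and $n(-a)\ge0$ because $a$ is not big. The Hahn--Banach theorem gives a $\Q$-linear $\gamma\le n$ with $\gamma(-a)=n(-a)$. For $b\ge0$ we have $\gamma(-b)\le n(-b)\le0$. From $n(\pm h)=\pm1$ we get $\gamma(h)=1$.
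\end{proof}

Fix $\gamma$, and put $\deg E=\gamma(c_1(E))$ and $\mu(E)=\deg E/\rk E$. On a finite cover $\rho$ we use the function $\gamma\circ\rho_*/\deg\rho$, so that degrees are unchanged by pullback.

Harder--Narasimhan filtrations exist, by the argument used for movable classes in \cite{GKP}. Indeed, slopes of subbundles of $E$ are bounded above, since $E$ embeds in a sum of line bundles. Let $r$ be the largest rank in which the supremum is approached. For subbundles $E_1,E_2$ we have
\[
\deg(E_1+E_2)^{\rm sat}+\deg(E_1\cap E_2)\ge\deg E_1+\deg E_2 .
\]
So two distinct subbundles of rank $r$ with slopes close to the supremum would span one of larger rank with slope close to the supremum. Hence the supremum is attained in rank $r$, and the rest of the construction is standard. We write $\mu_{\max}$ and $\mu_{\min}$ for the extreme slopes, and $E^{>0}$ for the step of the filtration formed by the positive slopes.

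The next lemma adapts an argument of Mehta and Ramanathan \cite{MR}.

\begin{lem}\label{lem:semistable}
Assume that $\Omega_X(\log D)$ is effectively filtered and that $\gamma(K_X+D)\le0$.
\begin{enumerate}
\item Harder--Narasimhan filtrations commute with pullback to finite covers. In particular $(E^{(p)})^{>0}=(E^{>0})^{(p)}$.
\item If $\mu_{\min}(E_1)>\mu_{\max}(E_2)$, then $\Hom\big(E_1,E_2\otimes\Omega_X(\log D)\big)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
On some finite cover, $\Omega_X(\log D)$ is filtered by line bundles whose degrees are nonnegative and have nonpositive sum. So these degrees are zero. It follows that (2) holds whenever the Harder--Narasimhan factors of $E_1$ and $E_2$ remain semistable on every finite cover.

We now show, by induction on the rank, that a semistable bundle $E$ remains semistable on every finite cover. Suppose that $E^{(p)}$ is not semistable, and let $E_1$ be its maximal destabilizing subbundle. The factors of $E_1$ and $E^{(p)}/E_1$ have smaller rank than $E$. By induction and the first paragraph, the second fundamental form $E_1\to(E^{(p)}/E_1)\otimes\Omega_X$ of the canonical connection vanishes. By Cartier descent $E_1$ comes from a subbundle of $E$, which is a contradiction.

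So all $E^{(p^m)}$ are semistable. Galois covers preserve semistability, by uniqueness of the filtration. Every finite extension of $k(X)$ lies in a finite Galois extension of some $k(X)^{1/p^m}$. This proves (1), and (2) follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Overview of the proof}

Step 1 reduces both theorems to the setting of Section \ref{ssec:tower}. Step 2 bounds the classes $c_1(N_i)$ from below for curves and proves Theorem \ref{thm:curves}. Step 3 shows that the Hodge bundle is effectively filtered when the $p$-rank is at least $g-1$. Step 4 is the descent on crystals. Step 5 deduces Theorem \ref{thm:abelian} and Corollary \ref{cor:exc}.

\subsection{Step 1: Reduction to families with level structure}

\begin{lem}\label{lem:tame}
An abelian scheme $A/U$ of relative dimension $g$ is tame in each of the following cases: $p>2g+1$; $A$ has semistable reduction at the generic points of $D$; $A$ has a level $N$ structure with $N\ge3$ prime to $p$.
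\end{lem}
\begin{proof}
If $p>2g+1$, choose an odd prime $\ell$ that is a primitive root modulo $p$. Then $p\nmid\ell^i-1$ for $1\le i\le 2g$, so $GL_{2g}(\mathbb F_\ell)$ has order prime to $p$. In the second case the inertia groups act unipotently on $A[\ell]$, hence through $\ell$-groups. The third case reduces to the second by Raynaud's criterion \cite[IX, 4.7]{SGA7}.
\end{proof}

Given a tame family, let $\rho:X'\to X$ be the normalization in $k(U)(A[\ell])$, and let $D'$ be the reduced preimage of $D$. The cover is \'etale over $U$ and tame along $D$, so $K_{X'}+D'=\rho^*(K_X+D)$. It therefore suffices to prove the theorems on $X'$ and to push forward. From now on we assume that the family is given by a morphism $\varphi:U\to M$, and we use the notation of Section \ref{ssec:tower}.

\subsection{Step 2: Families of curves}

Put $\varepsilon=1/(4g(g-1))$.

\begin{lem}\label{lem:curve}
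Let $f:S\to B$ be a stable curve of genus $g\ge2$ over a smooth projective curve, with smooth generic fiber. Every quotient bundle $Q$ of $f_*\omega_f^{\otimes2}$ satisfies $\deg Q\ge\varepsilon\,\omega_f^2\cdot\rk Q$.
\end{lem}
\begin{proof}
Let $\Phi$ be the class of a fiber, and put $t_0=\varepsilon\,\omega_f^2$. We first show, following \cite{Szpiro}, that $\omega_f-t_0\Phi$ is nef. It is positive on vertical curves. For a horizontal curve, make a base change to its normalization and pass to the minimal resolution of $S$. This reduces us to a section $P$ of a smooth semistable surface, so that $P^2=-\omega_f\cdot P$. The class $\omega_f-(2g-2)P$ is orthogonal to $\Phi$, and the Hodge index theorem gives
\[
0\ge\big(\omega_f-(2g-2)P\big)^2=\omega_f^2-4g(g-1)\,\omega_f\cdot P .
\]
This proves nefness.

Next let $q$ be a power of $p$. There is a generically surjective map
\begin{equation}\label{eq:trace}
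f_*\omega_f^{\otimes(q+1)}\longrightarrow\big(f_*\omega_f^{\otimes2}\big)^{(q)},
\end{equation}
namely the dual of the Frobenius map $(R^1f_*\omega_f^{-1})^{(q)}\to R^1f_*\omega_f^{-q}$. Indeed, on a smooth fiber $C$ and for $m\ge1$, the kernel of Frobenius $H^1(C,\omega_C^{-m})\to H^1(C,\omega_C^{-pm})$ embeds in $H^0(C,\omega_C^{1-pm})=0$.

Now take a rational number $a/b<t_0$ with $b>0$, and a point $x\in B$. The line bundle $\mathcal L=\omega_f^{\otimes b}\otimes f^*\cO(-ax)$ is ample, because $\omega_f-t_0\Phi$ is nef and relatively ample. Write $q+1=mb+j$ with $0\le j<b$. For large $q$ we have $H^1(S,\mathcal L^{\otimes m}\otimes\omega_f^{\otimes j})=0$, and hence
\[
H^1\big(B,f_*\omega_f^{\otimes(q+1)}\otimes\cO(-ma\,x)\big)=0 .
\]
By \eqref{eq:trace}, $H^1(B,Q^{(q)}\otimes\cO(-ma\,x))=0$ as well. Riemann--Roch gives $q\deg Q\ge(ma-1)\rk Q$. Let $q$ tend to infinity, and then let $a/b$ tend to $t_0$.
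\end{proof}

\begin{prop}\label{prop:Ni}
For each $i$, the class $c_1(N_i)-\varepsilon\rk(N_i)\,\varphi_i^*\kappa$ is pseudoeffective, and $\varphi_i^*\kappa$ is big.
\end{prop}
\begin{proof}
By \cite{deJong} there is an alteration $\tau:Y\to X_i$, with $Y$ smooth and projective, that has two properties. The map $\varphi_i$ extends to a morphism $\psi:Y\to\overline M$, and the generic quotient of $\psi^*\cE$ defined by $N_i$ extends to a locally free quotient $\cQ$ on all of $Y$. (Take $Y$ to dominate the graph of the rational map from $X_i$ to a Grassmann bundle of $\cE$.)

By Lemma \ref{lem:curve}, the class $c_1(\cQ)-\varepsilon\rk(N_i)\psi^*\kappa$ is nonnegative on every irreducible curve that meets $\psi^{-1}(M)$. A divisor class on $Y$ that is nonnegative on all movable curves is pseudoeffective. This is proved in \cite{BDPP}, and in \cite[Theorem 2.22]{FL} in arbitrary characteristic. So our class is pseudoeffective.

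Over a big open subset of $X_i$, the bundle $\cQ$ is the pullback of the image of $\varphi_i^*\cE\to N_i$. Hence $\tau_*c_1(\cQ)\le(\deg\tau)\,c_1(N_i)$, and the first assertion follows by pushing forward. The second follows in the same way, since $\kappa$ is ample and $\psi$ is generically finite onto its image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
We have $\rho_i^*\varphi_i^*\kappa=\kappa_f$, and this class is big. By Proposition \ref{prop:Ni}, each $\rho_i^*c_1(N_i)$ is pseudoeffective. So is $\rho_e^*c_1(N_e)-\varepsilon d\,\kappa_f$, because $N_e$ has rank $d$. Proposition \ref{prop:convex} now shows that \eqref{eq:szpiro} is pseudoeffective. Hence $K_X+D$ is big.
\end{proof}

\subsection{Step 3: Positivity of the Hodge bundle}

From now on $M=A_g[\ell]$. Consider a pair $(X,D)$ and a morphism from a big open subset of $X$ to $\overline M$ that maps the complement of $D$ into $M$. We pull back the crystal of Section \ref{ssec:crystal} and keep the notation $H$, $\omega$, $\lambda$. A prime divisor of $X$, which may lie in $D$, is called a \emph{jumping divisor} if the stable rank at its generic point is less than at the generic point of $X$.

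\begin{prop}\label{prop:hodge}
If the generic $p$-rank is at least $g-1$, then $\omega$ is effectively filtered, and $\lambda\le\Delta$ for a $\Q$-divisor $\Delta$ supported on jumping divisors.
\end{prop}
\begin{proof}
Suppose that the generic $p$-rank is $g$. Then $V:\omega\to\omega^{(p)}$ is generically bijective, and Lemma \ref{lem:filtered}(3) applies. The divisor of $\det V$ has class $(p-1)\lambda$ and consists of jumping divisors.

Suppose that the generic $p$-rank is $g-1$. The kernel $\alpha=\omega\cap\Ker V$ is a line subbundle of $\omega$, and the induced map
\[
\overline V:\omega/\alpha\longrightarrow(\omega/\alpha)^{(p)}
\]
is generically bijective. So $\omega/\alpha$ is effectively filtered. The maps $V$ and $\overline V$ have the same stable rank at every point. Thus the divisor of $\det\overline V$, which has class $(p-1)c_1(\omega/\alpha)$, consists of jumping divisors.

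Let $J\subseteq\omega^{(p)}$ be the saturation of $V(\omega)\simeq\omega/\alpha$. It is effectively filtered by Lemma \ref{lem:filtered}(2). Since $V$ maps $H$ onto $\omega^{(p)}$, and since $\omega$ and $\Ker V$ are Lagrangian,
\[
\omega^{(p)}/J\simeq H/(\omega+\Ker V)^{\rm sat}\simeq(\omega\cap\Ker V)^\vee=\alpha^{\vee}.
\]
The composite $\alpha^{(p)}\to\omega^{(p)}\to\alpha^\vee$ is nonzero. Otherwise $\alpha^{(p)}\subseteq J$, and $\overline V$ would have generic rank $g-2$. Therefore $-(p+1)c_1(\alpha)\ge0$.

It follows that $\omega^{(p)}$ is an extension of effectively filtered bundles, so $\omega$ is effectively filtered. It also follows that $\lambda=c_1(\omega/\alpha)+c_1(\alpha)\le c_1(\omega/\alpha)$.
\end{proof}

\subsection{Step 4: Descent on Dieudonn\'e crystals}

In this step we assume that $\Omega_X(\log D)$ is effectively filtered, and we fix a degree function with $\gamma(K_X+D)\le0$. So Lemma \ref{lem:semistable} is available. Let $\cM$ be any Dieudonn\'e crystal of rank $n$ on a big open subset of $(X,D)$. Write $H$ for its reduction and $I=\im V\subseteq H^{(p)}$. We call $\cM$ \emph{semipositive} if
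\[
\mu_{\min}(I)\ge0\ge\mu_{\max}(\Ker V),
\]
and we call $\deg I$ its \emph{height}. Jumping divisors are defined as in Step 3.

\begin{lem}\label{lem:hasse}
If $\cM$ is semipositive and $P$ is a jumping divisor, then $\gamma(P)\le(p-1)p^{n-1}\deg I$.
\end{lem}
\begin{proof}
Let $J\subseteq H^{(p^n)}$ be the saturation of the image of $V^n$. Its rank is the generic stable rank, and $V^{(p^n)}$ restricts to a generically bijective map $J\to J^{(p)}$. The determinant of this map vanishes along $P$, since otherwise the stable rank at $P$ would be at least $\rk J$. So $\gamma(P)\le(p-1)\deg J$.

On the other hand $J\subseteq I^{(p^{n-1})}$, and the quotient has nonnegative degree by Lemma \ref{lem:semistable}(1). So $\deg J\le p^{n-1}\deg I$.
\end{proof}

\begin{lem}\label{lem:descent}
If $\cM$ is semipositive, there is a semipositive Dieudonn\'e crystal $\cM'$ with the same rank and the same jumping divisors, whose height is $p^{-1}\deg I$.
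\end{lem}
\begin{proof}
Put $W=H^{>0}$. By Lemma \ref{lem:semistable}(2), $W$ is stable under the connection. By Lemma \ref{lem:semistable}(1), $W^{(p)}=(H^{(p)})^{>0}$, and hence $V(W)\subseteq W^{(p)}$. By \eqref{eq:zip} we have $\mu_{\max}(H^{(p)}/I)\le0$, so
\[
W^{(p)}\subseteq I=\Ker F .
\]
The bundle $I/W^{(p)}$ is a quotient of $I$ and a subbundle of $(H/W)^{(p)}$. Thus all its slopes are zero, and $\deg I=p\deg W$.

On each local lift let $\cM'\subseteq\cM$ be the preimage of $W$. It is locally free and stable under the connection. So it is preserved by the Taylor isomorphisms and defines a crystal. The inclusions just proved give
\[
V\cM'\subseteq\sigma^*\cM'\subseteq V\cM,\qquad F\sigma^*\cM'\subseteq p\cM\subseteq\cM' .
\]
In particular $\cM'$ is a Dieudonn\'e crystal. We mark its invariants by a prime.

The map $V$ identifies $\cM'/F\sigma^*\cM'$ with $I'$. The map $F$ identifies $V\cM/\sigma^*\cM'=I/W^{(p)}$ with $p\cM/F\sigma^*\cM'$. Since $\cM'/p\cM=W$, we obtain an exact sequence
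\[
0\longrightarrow I/W^{(p)}\longrightarrow I'\longrightarrow W\longrightarrow0 .
\]
Similarly, by \eqref{eq:zip},
\[
\Ker V'\simeq\sigma^*\cM'/V\cM'\subseteq V\cM/V\cM'\simeq H/W .
\]
These maps do not depend on the lifts, because the Taylor isomorphisms act as the identity on horizontal subquotients killed by $p$. So they are maps of bundles on $X$. They show that $\cM'$ is semipositive, with $\deg I'=\deg W=p^{-1}\deg I$.

Finally, $H'$ has the $V$-stable subbundle $p\cM/p\cM'\simeq H/W$, with quotient $W$, and these identifications respect $V$. Stable rank is additive in exact sequences, so $H$ and $H'$ have the same stable rank at each point of a big open subset.
\end{proof}

\begin{prop}\label{prop:jump}
If $\cM$ is semipositive, then $\gamma(P)=0$ for every jumping divisor $P$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:descent} $m$ times, and then Lemma \ref{lem:hasse}. This gives
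\[
0\le\gamma(P)\le(p-1)p^{n-1-m}\deg I
\]
for every $m\ge0$.
\end{proof}

\subsection{Step 5: Families of abelian varieties}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
By Proposition \ref{prop:hodge}, the Hodge bundle is effectively filtered on each $X_i$. There is a generically surjective map $\omega\otimes\omega\to N_i$. So $N_i$ is effectively filtered and $c_1(N_i)\ge0$, by Lemma \ref{lem:filtered}. By Proposition \ref{prop:convex} it is enough to show that $c_1(N_e)=K_{X_e}+D_e$ is big. We replace $(X,D)$ by $(X_e,D_e)$. Then $\Omega_X(\log D)=N_e$ is effectively filtered.

Suppose that $K_X+D$ is not big. Lemma \ref{lem:HB} provides a degree function with $\gamma(K_X+D)\le0$, and we are in the setting of Step 4. For the crystal of the family we have $I=\omega^{(p)}$ and $\Ker V\simeq(\omega^{(p)})^\vee$. Every quotient of $\omega^{(p)}$ has nonnegative degree by Lemma \ref{lem:filtered}(2), so this crystal is semipositive. Propositions \ref{prop:hodge} and \ref{prop:jump} now give
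\[
\gamma(\lambda)\le\gamma(\Delta)=0 .
\]
But $\lambda$ is big on $X$, because it is ample on the minimal compactification and the family has maximal variation. So $\gamma(\lambda)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exc}]
Let $Z$ be a closed subvariety of positive dimension, and let $U\to Z$ be projective and birational with $U$ normal. The induced family over $U$ has maximal variation, and it is tame by Lemma \ref{lem:tame}. Theorem \ref{thm:curves} gives (1). Theorem \ref{thm:abelian} shows that the exceptional locus of $A_g[N]$ lies in the closed locus of $p$-rank at most $g-2$. Lemma \ref{lem:MB} gives the opposite inclusion.
\end{proof}

\end{document}
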